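\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hel}{hel}
\DeclareMathOperator{\Ent}{Ent}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}

\title[Stability in the discrete entropy power inequality]%
  {Sharp stability in the discrete \\ entropy power inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip = 16pt

\begin{abstract}
We show that if independent random variables $X$ and $Y$ in a torsion-free
abelian group satisfy $H(X+Y)\le\frac12(H(X)+H(Y))+\frac12\log2+\delta$ with
$\delta\ge0$, then they are within Hellinger distance
$O(\sqrt\delta+e^{-H(X)})$ of discretized Gaussians of the same width,
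carried by arithmetic progressions with the same difference. A similar
statement holds in groups of prime order. The dependence on $\delta$ is best
possible. This solves the stability problem for Tao's discrete entropy power
inequality.
\end{abstract}

\maketitle

\section{Introduction}

Finite nonempty sets of integers satisfy $|A+B|\ge|A|+|B|-1$, and theorems of
Freiman and his successors show that large sets which nearly attain this bound
are nearly arithmetic progressions. Tao~\cite[Theorem~1.9]{Tao} found the
corresponding bound for the Shannon entropy: if $X$ and $X'$ are independent
and identically distributed in a torsion-free abelian group, then
\begin{equation}\label{e:tao}
  H(X+X')-H(X)\ge\tfrac12\log2-o(1)\qquad\text{as }H(X)\to\infty.
\end{equation}
An analogue for groups of prime order is due to Gavalakis, Kontoyiannis, and
Madiman~\cite{GKM}.

The constant $\frac12\log2$ is approached by Gaussians discretized along an
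arithmetic progression. The stability problem for \eqref{e:tao} asks whether
every nearly extremal distribution is close to one of these, and if so, how
close.

To our knowledge, the only case settled so far is that of log-concave
distributions on $\Z$, treated by Gavalakis and Kontoyiannis~\cite{GK}; there
the progression is given in advance. More has been done for the continuous
prototype of \eqref{e:tao}, the Shannon--Stam inequality, again under
additional hypotheses. Carlen and Soffer~\cite{CS} obtained qualitative
stability assuming uniform control of the tails, and \cite{GK} contains a
version for weak convergence under a moment condition. Ball, Barthe, and
Naor~\cite{BBN} gave a quantitative estimate in the presence of a spectral
gap. Courtade, Fathi, and Pananjady~\cite{CFP} and Eldan and
Mikulincer~\cite{EM} gave estimates under log-concavity assumptions. It is
also shown in~\cite{CFP} that stability fails in general if closeness is
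measured by the quadratic transport distance or by relative entropy.

We use the Hellinger distance $\hel(X,X'):=\|\sqrt f-\sqrt{f'}\|_2$, where $f$
and $f'$ are the mass functions (or densities) of $X$ and $X'$. Throughout,
$Z$ is a standard normal variable. A \emph{Gaussian pair} in an abelian group
$G$ consists of the laws of
  $$ \Gamma=a+\lfloor\mu+\sigma Z\rfloor v\quad\text{and}\quad
     \Gamma'=a'+\lfloor\mu'+\sigma Z\rfloor v, $$
where $a,a',v\in G$, $\mu,\mu'\in\R$, and $\sigma>0$. For $G$-valued $X$ and
$Y$, let
  $$ \eps(X,Y)^2:=\inf\big(\hel(X,\Gamma)^2+\hel(Y,\Gamma')^2\big), $$
the infimum extending over all Gaussian pairs. Our result requires nothing of
the distributions except finite entropy.

\begin{theorem}\label{t:main}
There are absolute constants $c,C>0$ with the following property. Let $G$ be a
torsion-free abelian group or a group of prime order, let $X$ and $Y$ be
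independent $G$-valued random variables of finite entropy, and write
$N:=e^{(H(X)+H(Y))/2}$. Then
  $$ H(X+Y)-\frac{H(X)+H(Y)}2\ge\frac12\log2+c\,\eps(X,Y)^2
         -C\Big(\frac1N+\frac N{|G|}\Big)^2, $$
where $N/|G|=0$ if $G$ is infinite.
\end{theorem}

The exponent of $\eps(X,Y)$ cannot be lowered. To see this, let $\xi$ have
density $1+t\chi$ with respect to the standard normal law, where $\chi$ is
bounded, nonzero, and orthogonal to the polynomials of degree at most $2$. If
$X$ and $Y$ are distributed as $\lfloor\sigma\xi\rfloor$ with $\sigma$ large,
then the left-hand side is at most $\frac12\log2+O(t^2)$, while $\eps(X,Y)$ is
of order $t$. We do not obtain numerical values for $c$ and $C$.

We reduce $X$ and $Y$ modulo an almost-period of $X+Y$, found by the sampling
method of Croot and Sisask~\cite{CrS}. The fibers account for the whole of
$\frac12\log2$, so that a structure theorem for very small doubling applies in
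the quotient. Modular reduction is used in this way for sets
in~\cite{LSm,CSS,LSe}, and the entropy identity involved is a form of the
fibring lemma of~\cite{GGMT}. To handle the fibers, we prove a sharp stability
estimate for the Shannon--Stam inequality on the line (Theorem~\ref{t:real}),
which is also free of additional hypotheses.

Section~\ref{s:prep} contains this estimate, the other tools, and a
qualitative form of Theorem~\ref{t:main}. The theorem is deduced in
Section~\ref{s:proof}.

\section{Preparations}\label{s:prep}

We freely use the basic properties of the entropy $H$, the differential
entropy $h$, and the mutual information $I$, including the data processing and
Pinsker inequalities. Logarithms are natural. The constants implicit in
$O(\cdot)$ and $\ll$ are absolute unless a subscript says otherwise. Recall
that $\hel^2\le\|f-f'\|_1\le2\hel$, that $\hel^2$ is subadditive under
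products, and that $\hel$ does not increase when the same map is applied to
both variables. When working with sequences we suppress the index, and write
$X\approx X'$ for $\hel(X,X')\to0$.

For independent discrete variables, and for independent real variables with
densities, respectively, let
\begin{align*}
  D(X,Y)&:=H(X+Y)-\tfrac12H(X)-\tfrac12H(Y),\\
  \Delta(X,Y)&:=h\big((X+Y)/\sqrt2\big)-\tfrac12h(X)-\tfrac12h(Y).
\end{align*}
The Shannon--Stam inequality says that $\Delta\ge0$. Since
$H(X+Y)\ge\max\{H(X),H(Y)\}$, we have
\begin{equation}\label{e:2D}
  0\le H(X+Y)-H(X)\le2D(X,Y),
\end{equation}
and similarly for $Y$. If $X'$ and $Y'$ are obtained by conditioning $X$ and
$Y$ to lie in sets of probability at least $1-\kappa\ge\frac12$, then
conditioning on the two indicators gives
\begin{equation}\label{e:trunc}
  D(X,Y)\ge(1-\kappa)^2D(X',Y')-O(\kappa\log(1/\kappa)).
\end{equation}
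The same holds for real variables, with $\Delta+\frac12\log2$ in place of $D$.

For real variables with densities, we define $\eps(X,Y)$ as before, with the
infimum taken over pairs of normal laws of equal variance. The main analytic
ingredient of our proof is as follows.

\begin{theorem}\label{t:real}
If $X_1$ and $X_2$ are independent real random variables of finite
differential entropy, then $\Delta(X_1,X_2)\gg\eps(X_1,X_2)^2$.
\end{theorem}

Following the scheme of Bianchi and Egnell~\cite{BE}, we prove a qualitative
statement and a local estimate. The former combines the transport proof of the
Shannon--Stam inequality due to Rioul~\cite{Ri} with the stability of the
sharp Young inequality.

\begin{theorem}[Special case of Christ~\cite{Ch}]\label{t:christ}
For nonzero, nonnegative $g_1,g_2,g_3\in L^{3/2}(\R)$, the ratio
  $$ \iint g_1(x)g_2(y)g_3(x+y)\,dx\,dy\Big/\prod_j\|g_j\|_{3/2} $$
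is at most $\sqrt3/2$, its value when all $g_j$ are multiples of the same
centered Gaussian function. If the ratio tends to $\sqrt3/2$ along a sequence,
then each $g_j/\|g_j\|_{3/2}$ is within $o(1)$ in $L^{3/2}$ of a function of
the form $ae^{-b(x-m)^2}$.
\end{theorem}

Call a real variable \emph{regular} if it is the sum of a bounded variable and
an independent nondegenerate normal one. Its density $f$ is then smooth and
positive, with Gaussian tails, and $|\log f(x)|$ grows at most quadratically.

\begin{lemma}\label{l:global}
If $X_1,X_2$ are independent and regular, and $\Delta(X_1,X_2)\to0$ along a
sequence, then $\eps(X_1,X_2)\to0$.
\end{lemma}

\begin{proof}
Write $X_i=T_i(Z_i)$, with $T_i$ increasing and $Z_1,Z_2$ independent standard
normal variables. Let $t_i:=T_i'(Z_i)$ and
  $$ U:=\frac{X_1+X_2}{\sqrt2},\quad W:=\frac{Z_1+Z_2}{\sqrt2},\quad
     V:=\frac{Z_1-Z_2}{\sqrt2}. $$
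Denote the densities of $X_i$, $U$, and $Z$ by $f_i$, $f$, and $g$. For fixed
$V$, the variable $U$ is an increasing function of $W$ with derivative
$(t_1+t_2)/2$. Hence $f_i(X_i)=g(Z_i)/t_i$, and the conditional density of $U$
satisfies $f(U\mid V)=2g(W)/(t_1+t_2)$. It follows that
  $$ \Delta(X_1,X_2)=I(U;V)+\E\log\frac{t_1+t_2}{2\sqrt{t_1t_2}}. $$
Both terms are nonnegative, so both tend to $0$. Thus $t_1/t_2\to1$ and, by
Pinsker's inequality, $f(U)/f(U\mid V)\to1$ in probability. As $t_1$ and $t_2$
are independent, after multiplying $X_1$ and $X_2$ by a common constant we
have $t_i\to1$ in probability. Consequently,
\begin{equation}\label{e:levels}
  (f_1(X_1),f_2(X_2),f(U))\to(g(Z_1),g(Z_2),g(W))\quad\text{in probability}.
\end{equation}

Let $g_i:=f_i^{2/3}$ for $i=1,2$, and $g_3(s):=\min\{f(s/\sqrt2),1\}^{4/3}$.
The first two functions have norm $1$, while
$\|g_3\|_{3/2}^{3/2}=\sqrt2\,\E\min\{f(U),1/f(U)\}$. The integral in
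Theorem~\ref{t:christ} equals
  $$ \E\,f_1(X_1)^{-1/3}f_2(X_2)^{-1/3}\min\{f(U),1\}^{4/3}. $$
By \eqref{e:levels}, bounded convergence, and Fatou's lemma, the lower limit
of the ratio is at least its value for $f_1=f_2=f=g$. In that case all $g_j$
are multiples of $e^{-x^2/3}$, so the ratio tends to $\sqrt3/2$.
Theorem~\ref{t:christ} gives $X_i\approx m_i+\sigma_iZ$ for some $m_i$ and
$\sigma_i$. Then $\sigma_if_i(X_i)$ converges in law to $g(Z)$, and
\eqref{e:levels} forces $\sigma_i\to1$.
\end{proof}

In the local estimate we split the perturbation according to its size, as is
done in~\cite{DEFFL} for the Sobolev inequality.

\begin{lemma}\label{l:local}
If $X_1,X_2$ are independent and regular, and $\eps:=\eps(X_1,X_2)$ is
sufficiently small, then $\Delta(X_1,X_2)\ge\eps^2/20$.
\end{lemma}

\begin{proof}
Since $\eps$ is small, the infimum defining it is attained. Translating and
scaling, we assume that both optimal laws are the standard normal law
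$\gamma$. All integrals and norms in this proof are with respect to $\gamma$.
Let $F_i$ be the density of $X_i$ relative to $\gamma$, and let
$r_i:=\sqrt{F_i}-1$, so that $\eps^2=\|r_1\|_2^2+\|r_2\|_2^2$. From
$\int F_i=1$ and the optimality of the means and of the variance, we get
\begin{equation}\label{e:orth}
  \int r_i=O(\eps^2),\qquad\int xr_i=0,\qquad\int(x^2-1)(r_1+r_2)=0.
\end{equation}

Define
  $$ (A\circ B)(u):=\int A\Big(\frac{u+y}{\sqrt2}\Big)
                         B\Big(\frac{u-y}{\sqrt2}\Big)\,d\gamma(y). $$
Then $\|A\circ B\|_2\le\|A\|_2\|B\|_2$, and $F_1\circ F_2$ is the relative
density of $(X_1+X_2)/\sqrt2$. The Ornstein--Uhlenbeck operator $PA:=A\circ1$
multiplies the Hermite polynomial of degree $k$ by $2^{-k/2}$. By Nelson's
theorem~\cite{Ne}, it is a contraction from $L^{3/2}$ to $L^2$, and from $L^2$
to $L^3$.

For $A\ge0$ with $\int A=a$, write $m(A):=\int xA$ and
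$\Ent(A):=\int A\log(A/a)$. Comparing the second moments, we find that
\begin{equation}\label{e:Delta}
  2\Delta(X_1,X_2)=\Ent(F_1)+\Ent(F_2)-2\Ent(F_1\circ F_2)+m(F_1)m(F_2).
\end{equation}
Let $0\le A\le F_1$ and $0\le B\le F_2$ have integrals $a$ and $b$. Applying
\eqref{e:Delta} and the Shannon--Stam inequality to $A/a$ and $B/b$, and using
the Gibbs inequality $\int Ft\le\Ent(F)+(\int F)\log\int e^t$, we obtain
\begin{equation}\label{e:dual}
  2\int(A\circ B)\,t\le b\Ent(A)+a\Ent(B)+m(A)m(B)+2ab\log\int e^t
\end{equation}
for every function $t\ge0$.

Let $L\ge3$ be a constant to be chosen at the end. Below, $o(\cdot)$ refers to
$\eps\to0$ with $L$ fixed, while the constants in $O(\cdot)$ do not depend on
$L$. Write $F_i-1=\alpha_i+\beta_i+b_i$, where the summands are the
restrictions of $F_i-1$ to the sets on which $|F_i-1|$ lies in
$[0,\frac1{10}]$, $(\frac1{10},L]$, and $(L,\infty)$, respectively. Let
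  $$ G_i:=F_i-b_i,\qquad\eta_i:=\int b_i,\qquad\eta:=\eta_1+\eta_2; $$
thus $b_i\ge0$ and $0\le G_i\le L+1$. In view of
\begin{equation}\label{e:r}
  r_i^2\le\min\{|F_i-1|,(F_i-1)^2\}\le6r_i^2,
\end{equation}
we have $\eta=O(\eps^2)$ and $\|\alpha_i\|_2=O(\eps)$, and the set where
$|F_i-1|>\frac1{10}$ has measure $O(\eps^2)$. Off this set,
$\alpha_i=2r_i+r_i^2$. Using H\"older's inequality, we conclude that
  $$ \|\beta_i\|_2=O_L(\eps),\qquad
     \|\beta_i\|_{3/2}+\|\alpha_i-2r_i\|_{3/2}=O_L(\eps^{4/3}). $$
By \eqref{e:orth}, it follows that $m(G_i)=o(\eps)$, and that the Hermite
components of $\alpha_1+\alpha_2$ of degree at most $2$ are $o(\eps)$.

\medskip\noindent
Step 1: The bounded parts. We have $G_1\circ G_2=1+\psi+\omega$, where
  $$ \psi:=P(\alpha_1+\alpha_2),\qquad
     \omega:=P(\beta_1+\beta_2)+(\alpha_1+\beta_1)\circ(\alpha_2+\beta_2). $$
The estimates above give $|\psi|\le\frac15$, $\|\omega\|_2=o(\eps)$, and
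  $$ \|\psi\|_2^2\le\tfrac18\|\alpha_1+\alpha_2\|_2^2+o(\eps^2)
        \le\tfrac14\big(\|\alpha_1\|_2^2+\|\alpha_2\|_2^2\big)+o(\eps^2). $$
Moreover, $F_1\circ F_2=G_1\circ G_2+R$, where
  $$ R:=b_1\circ G_2+G_1\circ b_2+b_1\circ b_2\ge0,\qquad\int R\le\eta. $$

Let $\Phi(t):=(1+t)\log(1+t)-t$, so that $\Ent(F)=\int\Phi(F-1)$ whenever
$\int F=1$. Since $\Phi(t)\le t^2$ for all $t\ge-1$, and
$\Phi(t)\le\frac23t^2$ for $|t|\le\frac14$, we have
$\Phi(\psi+\omega)\le\frac23(\psi+\omega)^2+O(\omega^2)$. Let $s:=\log(1+R)$.
By convexity, with $t=\psi+\omega$,
  $$ \Phi(t+R)-\Phi(t)\le R\log(1+t+R)\le Rs+|t|\min\{R,1\}
        \le Rs+2R+\omega^2. $$
Also, $\Phi(\alpha_i)\ge\frac5{11}\alpha_i^2$ and
$\Phi(b_i)\ge b_i\log b_i-b_i$. Writing $\Lambda(b):=\int b\log b$, and
noting that $\frac5{11}-\frac13>\frac19$, we derive from \eqref{e:Delta} that
\begin{multline}\label{e:step1}
  2\Delta(X_1,X_2)\ge\sum_i\Big(\frac19\|\alpha_i\|_2^2+\int\Phi(\beta_i)
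        +\Lambda(b_i)\Big)\\
     -2\int Rs+m(F_1)m(F_2)-O(\eta)-o(\eps^2).
\end{multline}

\medskip\noindent
Step 2: The large parts. We claim that
\begin{equation}\label{e:step2}
  2\int Rs\le\Lambda(b_1)+\Lambda(b_2)+m(F_1)m(F_2)
        -\tfrac1{10}\eta\log L+O(\eta)+o(\eps^2).
\end{equation}
This is clear if $\eta=0$, so assume that $0<\eta<1/L$. Let $E:=\{R\ge1\}$;
then $\int_E(1+R)\le2\eta$. Put
  $$ \theta(x):=\int G_2(y)\,1_E\Big(\frac{x+y}{\sqrt2}\Big)\,d\gamma(y). $$
Let $b'$ and $b''$ be the restrictions of $b_1$ to $\{\theta\ge\frac23\}$ and
$\{\theta<\frac23\}$, and let $\eta':=\int b'$.

We apply \eqref{e:dual} to $b'$ and $G_2$ with $t:=s+1_E\log(1/\eta)$. Here
$\int e^t\le4$, $\Ent(G_2)=o(1)$, $\int_Eb'\circ G_2\ge\frac23\eta'$, and
$\Ent(b')\le\Lambda(b')+\eta'\log(1/\eta)+\eta$. Therefore
\begin{equation}\label{e:b1}
  2\int(b'\circ G_2)s\le(1-\eta_2)\Lambda(b')+m(b')m(G_2)
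        -\tfrac13\eta'\log(1/\eta)+O(\eta).
\end{equation}

To treat $b''$, let $Q:=(L+1)P(1_E\sqrt{1+R})$. By Nelson's theorem,
$\int Q^3\le(L+1)^3(2\eta)^{3/2}\le\eta$ for $\eps$ small. If
$\theta(x)<\frac23$, then Jensen's inequality gives
  $$ \int G_2(y)\,s\Big(\frac{x+y}{\sqrt2}\Big)\,d\gamma(y)
       \le\log2+2\theta(x)\log\frac{Q(x)}{\theta(x)}
       \le\frac49\log^+\big(Q(x)^3\big)+O(1). $$
Since $b''\log^+(Q^3)\le b''\log b''+Q^3$, we get
$2\int(b''\circ G_2)s\le\frac89\Lambda(b'')+O(\eta)$. The Gibbs inequality
with $t=|x|$ shows that $|m(b'')|\le\Lambda(b'')+O(\eta\log(1/\eta))$, whence
$|m(b'')m(G_2)|\le o(1)\Lambda(b'')+o(\eps^2)$. As $\frac89<\frac9{10}$, it
follows that
\begin{equation}\label{e:b2}
  2\int(b''\circ G_2)s\le\big(1-\eta_2-\tfrac1{10}\big)\Lambda(b'')
        +m(b'')m(G_2)+O(\eta)+o(\eps^2).
\end{equation}

Adding \eqref{e:b1} and \eqref{e:b2}, and using
$\Lambda(b'')\ge(\eta_1-\eta')\log L$, we obtain
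  $$ 2\int(b_1\circ G_2)s\le(1-\eta_2)\Lambda(b_1)+m(b_1)m(G_2)
        -\tfrac1{10}\eta_1\log L+O(\eta)+o(\eps^2). $$
The symmetric estimate holds for $G_1\circ b_2$. Finally, \eqref{e:dual} with
$t=s$ gives
  $$ 2\int(b_1\circ b_2)s\le\eta_2\Lambda(b_1)+\eta_1\Lambda(b_2)
        +m(b_1)m(b_2)+o(\eps^2). $$
The sum of these three estimates is \eqref{e:step2}, because
$m(G_1)m(G_2)=o(\eps^2)$.

\medskip
We substitute \eqref{e:step2} into \eqref{e:step1}, and fix $L$ so large that
the resulting coefficient of $\eta$, which is $\frac1{10}\log L-O(1)$, is at
least $1$. By \eqref{e:r} and the inequality $\Phi(t)\ge(\sqrt{1+t}-1)^2$, we
get $2\Delta(X_1,X_2)\ge\frac19\eps^2-o(\eps^2)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:real}]
By \eqref{e:trunc}, it suffices to consider bounded densities with bounded
support. Adding independent normal variables of variance tending to $0$ then
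changes $\Delta$ and $\eps$ by $o(1)$, so we can assume that $X_1$ and $X_2$
are regular. If $\eps$ is small, we use Lemma~\ref{l:local}. Otherwise,
$\Delta\gg1\gg\eps^2$ by Lemma~\ref{l:global}.
\end{proof}

For the rest of this section, $X$ and $Y$ are independent, finitely supported
variables in an abelian group $G$. We write $D:=D(X,Y)$, define $N$ as in
Theorem~\ref{t:main}, and denote by $r$ the mass function of $X+Y$. The
translation by $w\in G$ is denoted by $\tau_w$.

\begin{lemma}\label{l:spread}
If $D\le1$, then $\P(X\in A)\log(N/|A|)\le4$ for every finite nonempty set
$A\subseteq G$, and similarly for $Y$.
\end{lemma}

\begin{proof}
Let $\alpha:=\P(X\in A)$. We have
\begin{align*}
  H(X+Y)&\ge\alpha H(Y)+(1-\alpha)H(X\mid X\notin A),\\
  H(X)&\le\log2+\alpha\log|A|+(1-\alpha)H(X\mid X\notin A).
\end{align*}
Subtract, and note that $H(X+Y)-H(X)\le2$ and $H(Y)\ge\log N-1$ by
\eqref{e:2D}.
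\end{proof}

The next lemma is an entropy version of the argument of~\cite{CrS}.

\begin{lemma}\label{l:period}
If $D\le1$ and $N\to\infty$ along a sequence, then there are elements $w\ne0$
with $\|r-\tau_wr\|_1\to0$.
\end{lemma}

\begin{proof}
Fix a large integer $k$. Let $X_1,\dots,X_k$ be copies of $X$, independent of
each other and of $Y$. With $q$ denoting the mass function of $Y$, let
$\hat r(s):=\frac1k\sum_jq(s-X_j)$; thus $\E\hat r=r$. Split each term
$q(s-X_j)$ according to whether it exceeds $\sqrt k\,r(s)$. The smaller terms
contribute a variable of variance at most $r(s)^2/\sqrt k$ to $\hat r(s)$. The
larger ones have expected total mass $\P(q(Y)>\sqrt k\,r(X+Y))$, which is
$O(1/\log k)$ since
  $$ \E\log^+\frac{q(Y)}{r(X+Y)}\le I(X;X+Y)+1\le3. $$
Hence $\E\|\hat r-r\|_1\ll1/\log k$.

Let $S:=(X_1+Y,\dots,X_k+Y)$. By \eqref{e:2D},
$I(Y;S)\le k(H(X+Y)-H(X))\le2k$. Let $(X_1',\dots,X_k',Y')$ be a conditionally
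independent copy of $(X_1,\dots,X_k,Y)$ given $S$, and let $w:=Y-Y'$. Then
$X_j'=X_j+w$ for all $j$, and therefore
  $$ \E\|r-\tau_wr\|_1\le2\,\E\|\hat r-r\|_1\ll1/\log k. $$
By data processing,
  $$ \P(Y=Y')\log(1/\max q)\le I(Y;Y')+\log2\le2k+\log2, $$
and $\max q\to0$ by Lemma~\ref{l:spread}. Thus $\P(w=0)\to0$, and eventually
some $w\ne0$ satisfies $\|r-\tau_wr\|_1\ll1/\log k$. It remains to let $k$
grow slowly.
\end{proof}

We now describe the modular reduction. Suppose that $G$ is torsion-free and
$w\ne0$. Choose a homomorphism $\pi\colon G\to\R$ with $\pi(w)=1$, and let a
bar denote the image in $G/\Z w$. With $U_1,U_2$ uniform on $[0,1)$ and
independent of everything else, put
  $$ \xi:=\pi(X)+U_1,\qquad\zeta:=\pi(Y)+U_2. $$
By $\xi_a$ and $\zeta_b$ we denote these variables conditioned on $\bar X=a$
and on $\bar Y=b$. Finally, with the convention $0/0=0$, let
  $$ T_w:=\sum_G\frac{(r-\tau_wr)^2}{r+\tau_wr}\le\|r-\tau_wr\|_1. $$

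\begin{lemma}\label{l:reduction}
With this notation,
\begin{multline*}
  D(\bar X,\bar Y)+\sum_{a,b}\P(\bar X=a,\bar Y=b)\,\Delta(\xi_a,\zeta_b)
     +I(\xi+\zeta;\bar X\mid\bar X+\bar Y)\\
  \le D-\tfrac12\log2+T_w.
\end{multline*}
\end{lemma}

\begin{proof}
The map $\pi$ takes each coset of $\Z w$ bijectively onto a coset of $\Z$.
Hence $h(\xi\mid\bar X)=H(X\mid\bar X)$ and
$h(\zeta\mid\bar Y)=H(Y\mid\bar Y)$, and by the chain rule the left-hand side
equals
  $$ H(\bar X+\bar Y)+h(\xi+\zeta\mid\bar X+\bar Y)-\log N-\tfrac12\log2. $$
Adding $U_1+U_2$ interpolates a mass function linearly. The first two terms
therefore sum to $\int_0^1H(r_t)\,dt$, where $r_t:=tr+(1-t)\tau_wr$. The
difference $H(r_t)-H(r)$ is the average, with the weights $t$ and $1-t$, of
the relative entropies of $r$ and $\tau_wr$ with respect to $r_t$. Bounding
these by the $\chi^2$-divergences, we get
  $$ H(r_t)-H(r)\le t(1-t)\sum(r-\tau_wr)^2/r_t\le T_w. \qedhere $$
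\end{proof}

In the quotient we use the following structure theorem.

\begin{theorem}[Green--Manners--Tao~{\cite[Theorem~1.3]{GMT}}]\label{t:GMT}
If $D$ is smaller than an absolute constant, then there is a finite subgroup
$K\le G$ such that $D(X,U_K)\ll D$ and $D(Y,U_K)\ll D$, where $U_K$ is uniform
on $K$.
\end{theorem}

\begin{corollary}\label{c:coset}
There is a finite subgroup $K\le G$ such that each of $X$ and $Y$ is within
Hellinger distance $O(\sqrt D)$ of the uniform law on a $K$-coset.
\end{corollary}

\begin{proof}
We can assume that $D$ is small. We have
  $$ 2D(X,U_K)=H(X\bmod K)+\big(\log|K|-H(X\mid X\bmod K)\big), $$
and both summands are nonnegative. The first shows that some coset has
probability $1-O(D)$. The second shows that, conditioned on this coset, $X$
has relative entropy $O(D)$ with respect to the uniform law; and relative
entropy dominates $\hel^2$. The same applies to $Y$.
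\end{proof}

For groups of prime order we need two more results.

\begin{theorem}[Special case of Tao~{\cite[Theorem~1.8]{Tao}}]\label{t:tao}
Suppose that $H(S+S')\le H(S)+2$, where $S'$ is an independent copy of $S$.
Then there are a coset progression $A_0$ of bounded rank and a variable $S_0$,
possibly dependent on $S$, such that $H(S_0)\ll1$ and $S+S_0$ is uniform on
$A_0$.
\end{theorem}

\begin{corollary}\label{c:set}
If $D\le1$ and $0<\kappa<1$, then there is a set $A\subseteq G$ with
$|A|\ll_\kappa N$ and $|A+A|\ll_\kappa|A|$ such that each of $X$ and $Y$ lies
in some translate of $A$ with probability at least $1-\kappa$.
\end{corollary}

\begin{proof}
By the submodularity of entropy, $S:=X+Y$ satisfies $H(S+S')-H(S)\le2D$, so
Theorem~\ref{t:tao} applies. We have $|A_0|\ll N$ and $|A_0+A_0|\ll|A_0|$. By
Markov's inequality, $\P(S_0\in B)\ge1-\kappa$ for some set $B$ of size
$O_\kappa(1)$. Thus $\P(X+Y\in A)\ge1-\kappa$ with $A:=A_0-B$, and we conclude
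by fixing a suitable value of $Y$ or of $X$.
\end{proof}

\begin{theorem}[Bilu--Lev--Ruzsa~\cite{BLR}]\label{t:BLR}
For every $M$ there is $c_M>0$ such that if $p$ is a prime, and
$A\subseteq\Z/p\Z$ satisfies $|A+A|\le M|A|$ and $|A|\le c_Mp$, then reduction
modulo $p$ is a Freiman isomorphism of some set of integers onto $A$.
\end{theorem}

We can now prove the qualitative form of our result.

\begin{proposition}\label{p:qual}
Suppose that, along a sequence of torsion-free groups or groups of prime
order, $N\to\infty$, $N/|G|\to0$, and $D\le\frac12\log2+o(1)$. Then
$\eps(X,Y)\to0$.
\end{proposition}

\begin{proof}
Passing to subsequences, we consider the two types of groups separately.

\medskip\noindent
Case (i): The groups are torsion-free. Take $w$ from Lemma~\ref{l:period}. The
three terms on the left-hand side of Lemma~\ref{l:reduction} are nonnegative,
so each of them tends to $0$.

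By Corollary~\ref{c:coset}, after translating $X$ and $Y$ we have
$\bar X\approx U_K\approx\bar Y$ for a finite subgroup $K\le G/\Z w$. The
preimage of $K$ in $G$ is torsion-free and contains $\Z w$ with finite index.
It is thus a cyclic group $\Z v$, with $w=qv$ and $q=|K|$. In what follows,
$a$ and $b$ are independent and uniform on $K$, and statements involving them
hold in probability.

By Theorem~\ref{t:real}, $\xi_a\approx m_a+\sigma_aZ$ and
$\zeta_b\approx m'_b+\sigma'_bZ$, where $\sigma_a/\sigma'_b\to1$. Since $a$
and $b$ are independent, we can replace $\sigma_a$ and $\sigma'_b$ with a
single nonrandom number $\sigma$.

Let $m''_s$ be a median of $\xi+\zeta$ conditioned on $\bar X+\bar Y=s$. By
Pinsker's inequality, the law of $\xi_a+\zeta_b$ is within $o(1)$ of this
conditional law for $s=a+b$. Therefore
  $$ (m_a+m'_b-m''_{a+b})/\sigma\to0. $$
The variables $m_a/\sigma$, $m'_b/\sigma$, and $m''_{a+b}/\sigma$ are pairwise
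independent. Consider the absolute values of their characteristic functions.
Each is the product of the other two up to $o(1)$, uniformly on bounded
intervals. Their maximum $M(t)$ is continuous, and satisfies $M(0)=1$ and
$M\le M^2+o(1)$. Hence $M\to1$ uniformly on bounded intervals, and then so do
all three functions. It follows that $m_a=m+o(\sigma)$ and
$m'_b=m'+o(\sigma)$ with nonrandom $m$ and $m'$. Thus,
  $$ (\bar X,\xi)\approx(a,m+\sigma Z),\qquad
     (\bar Y,\zeta)\approx(b,m'+\sigma Z), $$
where $Z$ is independent of $a$ and $b$. The choice of $w$ gives
$\xi+\zeta\approx\xi+\zeta+1$, whence $\sigma\to\infty$.

If $\bar X\in K$, then $X=kv$, where $k$ is the unique integer in
$(q\xi-q,q\xi]$ whose residue modulo $q$ is that prescribed by $\bar X$.
Applied to the pair $(a,m+\sigma Z)$, this rule produces
$\lfloor qm+q\sigma Z\rfloor-j$, with $j$ uniform on $\{0,\dots,q-1\}$ and
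independent of $Z$. As $\sigma\to\infty$, the shift by $j$ is negligible, and
$X\approx\lfloor qm+q\sigma Z\rfloor v$. In the same way,
$Y\approx\lfloor qm'+q\sigma Z\rfloor v$.

\medskip\noindent
Case (ii): The groups have prime order. Apply Corollary~\ref{c:set}, with
$\kappa\to0$ so slowly that Theorem~\ref{t:BLR} applies to $A$. Translate $X$
and $Y$, condition them to lie in $A$, and lift them to integer variables
$X'$ and $Y'$. By \eqref{e:trunc}, $D(X',Y')\le\frac12\log2+o(1)$. By
Lemma~\ref{l:spread}, the largest atoms of $X'$ and $Y'$ tend to $0$, so their
entropies tend to infinity. Case~(i) gives $\eps(X',Y')\to0$, and the result
follows on reducing modulo $|G|$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

In view of \eqref{e:trunc}, we can assume that $X$ and $Y$ are finitely
supported. Write $D:=D(X,Y)$, $\eps:=\eps(X,Y)$, and $\delta:=1/N+N/|G|$. We
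want to show that
\begin{equation}\label{e:goal}
  c\,\eps^2\le D-\tfrac12\log2+C\delta^2.
\end{equation}
Since $D\ge0$ and $\eps\le2$, this holds with suitable constants whenever
$\delta$ or $D-\frac12\log2$ exceeds a fixed positive number. By
Proposition~\ref{p:qual}, we can therefore assume that $D\le1$, and that
$\eps_1:=\eps+\delta$ is as small as we please.

Choose a Gaussian pair with $\hel(X,\Gamma)^2+\hel(Y,\Gamma')^2\le\eps_1^2$.
Translating $X$ and $Y$, we arrange that
  $$ \Gamma=\lfloor\mu+\sigma Z\rfloor v,\quad
     \Gamma'=\lfloor\mu'+\sigma Z\rfloor v,\qquad\mu,\mu'\in[0,1). $$
The set $\{kv\colon|k|\le3\sigma+1\}$ carries at least half of the mass of
$X$. By Lemma~\ref{l:spread}, its size is $\gg N$. Hence $v\ne0$ and
$\sigma\gg N$.

Suppose first that $G$ is torsion-free. We apply Lemma~\ref{l:reduction} with
$w=v$. The probability $\kappa:=\P(\bar X\ne0)+\P(\bar Y\ne0)$ is at most
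$\eps_1^2$. The squared Hellinger distance from $\bar X$ to the uniform law on
a finite coset is at least $\P(\bar X\ne0)$ if the coset is $\{0\}$, and is
$\gg1$ otherwise; the same is true for $\bar Y$. Thus
$\kappa\ll D(\bar X,\bar Y)$ by Corollary~\ref{c:coset}. Conditioned on
$\bar X=\bar Y=0$, the variables $X$ and $Y$ become $\lfloor\xi_0\rfloor v$
and $\lfloor\zeta_0\rfloor v$. Consequently, Theorem~\ref{t:real} and
Lemma~\ref{l:reduction} yield
\begin{equation}\label{e:almost}
  \eps^2\ll\kappa+\eps(\xi_0,\zeta_0)^2
     \ll D(\bar X,\bar Y)+\Delta(\xi_0,\zeta_0)
     \ll D-\tfrac12\log2+T_v.
\end{equation}

To estimate $T_v$, let $\gamma_1$ and $\gamma_2$ be the mass functions of
$\Gamma$ and $\Gamma'$, and write those of $X$ and $Y$ as $\gamma_1+e_1$ and
$\gamma_2+e_2$. Let $u_i$ be the restriction of $e_i$ to
$\{|e_i|\le\gamma_i\}$. As in \eqref{e:r}, we have
  $$ \sum u_i^2/\gamma_i\ll\eps_1^2,\qquad\|e_i-u_i\|_1\ll\eps_1^2,\qquad
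     \|e_i\|_1\ll\eps_1. $$
Put $\rho:=\gamma_1*\gamma_2$ and $\rho^+:=\rho+\tau_v\rho$. Since
$\hel(\sigma Z,\sigma Z+1)\ll1/\sigma\ll\delta$, data processing gives
  $$ \|\gamma_i-\tau_v\gamma_i\|_1\ll\delta,\qquad
     \sum(\rho-\tau_v\rho)^2/\rho^+\ll\delta^2. $$
By the Cauchy--Schwarz inequality, $\sum(u_1*u_2)^2/\rho\ll\eps_1^4$. The mass
function $r$ of $X+Y$ satisfies $r-\tau_vr=A+B$, where
\begin{align*}
  A&:=(1-\tau_v)(\rho+u_1*u_2),\\
  B&:=(1-\tau_v)(\gamma_1*e_2+e_1*\gamma_2+e_1*e_2-u_1*u_2),
\end{align*}
and the preceding estimates show that
  $$ \sum A^2/\rho^+\ll\delta^2+\eps_1^4,\qquad
     \|B\|_1\ll\eps_1\delta+\eps_1^3. $$

Let $\Omega$ be the set where $r+\tau_vr<\rho^+/2$. The Hellinger distance
between $r$ and $\rho$ is at most $\eps_1$, so
$\sum_\Omega\rho^+\ll\eps_1^2$. Every summand of $T_v$ is at most $|A+B|$. Off
$\Omega$, it is therefore at most $2|B|$ if $|A|\le|B|$, and at most
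$8A^2/\rho^+$ otherwise. Using the Cauchy--Schwarz inequality on $\Omega$, we
obtain
  $$ T_v\ll\|B\|_1+\sum A^2/\rho^++\sum_\Omega|A|
        \ll\eps_1^3+\eps_1\delta\ll\eps^3+\eps\delta+\delta^2. $$
Substitute this into \eqref{e:almost}. As $\eps$ is small, and
$2\eps\delta\le t\eps^2+\delta^2/t$ for every $t>0$, we get \eqref{e:goal}.

Finally, suppose that $G=\Z/p\Z$ with $p$ prime. Applying an automorphism, we
assume that $v=1$. By Corollary~\ref{c:set}, a set of size $O(N)$ carries half
of the mass of $X$, and hence a quarter of that of $\Gamma$. The atoms of
$\Gamma$ are $O(1/\sigma+1/p)$, and $N/p$ is small; consequently,
$\sigma\ll N\le\delta p$. Let $\ell:=\sqrt\delta\,p$, and call a residue
\emph{distant} if it has no representative in $[-\ell,\ell]$. The variables
$\Gamma$ and $\Gamma'$ are distant with probability $O(\delta^2)$, so $X$ and
$Y$ are distant with probability $O(\eps_1^2)$.

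For an integer $t\in[p/3,2p/3]$, let $X'$ and $Y'$ be the representatives of
$X$ and $Y$ in $(t-p,t]$. If $X'+Y'\notin(t-p,t]$, then either both $X$ and
$Y$ are distant, or one of them is distant and lies within $\ell$ of $t$
modulo $p$. Averaging over $t$, we find a value for which this event has
probability
  $$ O(\eps_1^4+\eps_1^2\sqrt\delta)=O(\eps_1^{5/2}). $$
The sum $X'+Y'$ is determined by $X+Y$ together with a carry in $\{-1,0,1\}$,
which vanishes off this event. Hence $D(X',Y')\le D+O(\eps_1^{9/4})$. The
variables $X'$ and $Y'$ have the same entropies as $X$ and $Y$, and
$\eps\le\eps(X',Y')$. The case $G=\Z$, already proved, now gives
  $$ c\,\eps^2\le D-\tfrac12\log2+C\delta^2+O(\eps^{9/4}+\delta^{9/4}). $$
Since $\eps$ is small, \eqref{e:goal} follows with adjusted constants. \qed

\end{document}
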